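\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ab}{{\rm ab}}

\title{Coexact Spectral Gaps and Gromov Hyperbolicity of 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a spectral gap on coexact 1-forms forces a homology 3-sphere of bounded geometry to be a Gromov hyperbolic metric space. The hyperbolicity constant is bounded independently of the volume, and the bound is sharp up to a logarithm. For an open 3-manifold of bounded geometry with vanishing first homology, we prove that the absence of torsion in the second $L^p$-cohomology, for a single $1<p<\infty$, implies hyperbolicity, and that for no such $p$ does the $L^p$-cohomology vanish in all degrees.
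\end{abstract}

\section{Introduction}\label{sec1}

The inequalities of Cheeger and Buser give a geometric meaning to the first eigenvalue of the Laplacian on functions, with constants which do not depend on the volume. On a closed oriented 3-manifold $M$, the rest of the Hodge spectrum is carried by the coexact 1-forms. Its smallest eigenvalue $\lambda(M)$ measures the size of the Abelian Chern--Simons pairing $\int\alpha\wedge d\beta$, and it plays a role in Seiberg--Witten theory \cite{LL} and in the study of torsion in homology \cite{AAGLZ}.

Lipnowski and Stern \cite{LS}, Rudd \cite{Ru}, and Boulanger and Courtois \cite{BC} have compared $\lambda(M)$ with isoperimetric ratios of closed curves. As pointed out in \cite{AAGLZ}, the constants in these comparisons deteriorate when the manifold grows. Yet there are infinitely many hyperbolic integer homology spheres with a uniform gap \cite{AAGLZ}, and it has remained an open problem to determine what such a gap implies for the geometry on a large scale. The restrictions obtained in \cite{AAGLZ} assume a tame limit or a bound on the rank of the fundamental group. The results of Zung on torsion \cite{Zu}, and the theorem of Kielak and Nowak \cite{KN} that cocycle expansion of a residual tower of covers implies hyperbolicity, start from filling inequalities in the volume or Hamming norm.

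In this article we show that the spectral gap controls the thinness of geodesic triangles. Let $M$ be a rational homology sphere of bounded geometry, let $m$ be the exponent of $H_1(M,\Z)$, and let $\delta(M)$ be the Gromov hyperbolicity constant of the compact metric space $M$. We prove that
\begin{equation}\label{main}
\delta(M)\le \frac{C}{\sqrt{\lambda(M)}}\,\log\Big(2+\frac{m}{\lambda(M)}\Big)
\end{equation}
with a universal constant $C$. The factor $m$ is necessary, but it disappears if $M$ is replaced, on the right-hand side, by its universal Abelian cover.

The second problem that we consider goes back to Gromov \cite[Section~8]{Gr}: can the $L^p$-cohomology of a uniformly contractible manifold vanish in all degrees? For $p=2$ this is the zero-in-the-spectrum question \cite{Lo,FW}, which is usually approached through index theory. For $p\ne2$ that tool is not available, and the known information comes mainly from homogeneous or negatively curved spaces \cite{GoT,Pa}. We answer the question in dimension three, in bounded geometry and for all $1<p<\infty$, assuming only that $H_1(M,\Z)=0$. Under the same hypotheses we show that $M$ is Gromov hyperbolic as soon as its second $L^p$-cohomology is Hausdorff for one value of $p$.

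All the proofs use the integrality of linking numbers. A fat geodesic triangle, regarded as a current, has a vector potential whose size is controlled by the gap. Since the periods of the potential are linking numbers, it integrates to a circle-valued function which winds around the triangle and varies slowly. This function and the distance functions then produce 1-forms which violate the gap.

The article is organized as follows. The loops, their potentials and their phases are constructed in Section~\ref{sec2}. Section~\ref{sec3} contains two estimates for the curl operator. Inequality \eqref{main} and its consequences are proved in Section~\ref{sec4}. Sections~\ref{sec5} and~\ref{sec6}, which do not depend on Sections~\ref{sec3} and~\ref{sec4}, deal with $L^p$-cohomology. The conclusions are in Section~\ref{sec7}.

\section{Loops and holonomies}\label{sec2}

\subsection{General properties}

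Manifolds are connected, oriented, complete and without boundary. We say that the 3-manifold $M$ has \emph{bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. Then balls of radius less than $1/2$ are convex, normal coordinates on them are uniformly bi-Lipschitz, and a ball of radius $r$ has volume at most $Ce^{2r}$. Unless otherwise stated, $M$ has bounded geometry and $C$, $c$ denote positive universal constants.

The \emph{defect} of a triangle with minimizing geodesic sides is the largest distance from a point of one side to the union of the other two. The supremum of the defects is denoted by $\delta(M)$, and $M$ is Gromov hyperbolic when $\delta(M)<\infty$.

When $M$ is closed, let $D=*d$ be the curl operator on 1-forms. It is self-adjoint, its kernel consists of the closed forms, and the smallest absolute value of a non-zero eigenvalue is $\sqrt{\lambda(M)}$. Replacing $\alpha$ by its coexact part, one finds
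\begin{equation}\label{CS2}
\Big|\int_M\alpha\wedge d\beta\Big|\le\lambda(M)^{-1/2}\|d\alpha\|_2\|d\beta\|_2 .
\end{equation}
Applied to a fixed form supported in a normal chart, this inequality gives $\lambda(M)\le C$.

\subsection{Fat loops}

\begin{definition}
Let $R>0$. An \emph{$R$-loop} centred at $o\in M$ is a closed curve $\gamma$ of length at most $50R$, made of a unit speed minimizing geodesic $\sigma:[-R,R]\to M$ with $\sigma(0)=o$, and of at most seven further minimizing segments which stay at distance at least $R$ from $o$.
\end{definition}

The following is a version of a standard argument, see \cite[III.H.2.9]{BH}.

\begin{proposition}\label{P:loop}
If $M$ contains no $R$-loop with $R>R_0$, then $\delta(M)\le2R_0$.
\end{proposition}

\begin{proof}
Fix $\ell>0$, and let $2R$ be the supremum of the defects of the triangles of perimeter at most $\ell$. It is enough to construct an $R$-loop when $R>0$. Choose such a triangle $xyz$, with a point $o\in[x,y]$ at distance at least $R$ from $[x,z]\cup[z,y]$.

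If $d(o,x)\ge3R$, let $x'\in[x,o]$ be at distance $3R$ from $o$, and let $x''\in[x,z]\cup[z,y]$ satisfy $d(x',x'')\le2R$. Otherwise put $x'=x''=x$. Define $y'$ and $y''$ in the same way. The segments $[x',x'']$ and $[y',y'']$ stay at distance at least $R$ from $o$, and $d(x'',y'')\le10R$.

We now join $x''$ to $y''$. If they lie on the same side, we follow that side. If they lie on different sides and $d(x'',z)\le13R$, we pass through $z$, at a cost of at most $36R$. In the remaining case, take $v\in[x'',z]$ with $d(x'',v)=13R$. The triangle $x''y''z$ has perimeter at most $\ell$, and $v$ is at distance at least $3R$ from $[x'',y'']$. So $v$ is within $2R$ of a point $v'\in[z,y'']$. Since $d(v,o)\ge8R$, the path $x''v\,v'y''$ stays at distance at least $R$ from $o$, and its length is at most $13R+2R+25R$. In all cases, adding $x''x'y'y''$ gives an $R$-loop.
\end{proof}

In the rest of this section $R\ge10$, and $\gamma$ is either an $R$-loop or a geodesic line $\sigma:\R\to M$ (that is, an isometric embedding) with $\sigma(0)=o$. The function
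\begin{equation}\label{b0}
b_0(x)=d(x,\sigma(-R))-R
\end{equation}
is 1-Lipschitz, and $b_0(\sigma(t))=t$ for $|t|\le R$.

\subsection{Smoothing of the current}

Choose successive points $x_i$ on $\gamma$, including the corners, which cut it into arcs of length at most $1/20$, in such a way that each unit ball contains at most $C$ of them. Let $a_i$ be independent random points, where $a_i$ has a smooth density bounded by $C$ and supported in $B(x_i,1/20)$. Let $\gamma_a$ be the curve which joins each $a_i$ to $a_{i+1}$ by a straight segment in the normal chart at $x_i$. With the obvious parametrization, $\gamma_a$ is within $1/5$ of $\gamma$ at all times, and it is properly homotopic to $\gamma$ inside the $1/10$-neighbourhood of $\gamma$.

\begin{definition}
The \emph{smoothed current} of $\gamma$ is the closed 2-form $\omega$ such that
\[
\int_M\omega\wedge\beta={\mathbb E}\int_{\gamma_a}\beta
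\]
for every compactly supported 1-form $\beta$.
\end{definition}

In the point $(1-t)a_i+ta_{i+1}$, one of the two coefficients is at least $1/2$. Integrating first over the corresponding variable, one sees that $\omega$ is smooth and that $|\omega|\le C$. Its support lies in the $1/10$-neighbourhood of $\gamma$. In particular $\|\omega\|_p\le CR^{1/p}$ for an $R$-loop and $p\ge1$.

\subsection{Holonomy and linking}

A closed curve determines a differential character, or Deligne--Beilinson class, whose holonomy along a disjoint null-homologous curve is trivial because linking numbers are integers \cite{CS,GT}. We need this fact in the following form. Let $V=\{x: d(x,\gamma)>1/2\}$.

\begin{proposition}\label{P:phase}
Suppose that $H_1(M,\Z)$ is finite, of exponent $m$. Let $\pi:N\to M$ and $k$ be given either by $N=M$ and $k=m$, or by the universal Abelian cover $N=M^\ab$ and $k=1$. For every smooth 1-form $\eta$ on $M$ with $d\eta=\omega$, there is a smooth function $w:\pi^{-1}(V)\to U(1)$ such that
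\begin{equation}\label{phase}
dw=2\pi ik\,w\,\pi^*\eta .
\end{equation}
\end{proposition}

\begin{proof}
The form $\eta$ is closed on $V$. Let $\zeta$ be the projection of a loop in $\pi^{-1}(V)$. In both cases $k\zeta$ bounds an integral 2-chain $S$ in $M$, so that $k\int_\zeta\eta=\int_S\omega$. All the curves $\gamma_a$ are properly homotopic to $\gamma$ away from $V$. Hence $\omega$ represents the Poincar\'e dual of $\gamma$ relative to $V$, and $\int_S\omega$ is the intersection number of $S$ with $\gamma$, which is an integer. One can therefore put $w=\exp\{2\pi ik\int\pi^*\eta\}$ on each component of $\pi^{-1}(V)$.
\end{proof}

We call $w$ the \emph{phase} of $\eta$. If $\chi$ is a smooth function which vanishes on the support of $\omega$, then
\begin{equation}\label{thom}
d\chi\wedge\eta=\omega-d\big((1-\chi)\eta\big).
\end{equation}

\section{The curl operator}\label{sec3}

\subsection{Decay of the potential}

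\begin{proposition}\label{P:decay}
Let $M$ be a rational homology sphere and put $\mu=\sqrt{\lambda(M)}$. Let $\omega$ be the smoothed current of an $R$-loop $\gamma$, and let $\eta$ be the coexact 1-form with $d\eta=\omega$. If $d(x,\gamma)\ge s\ge10$, then
\[
|\eta(x)|\le C\mu^{-1}\sqrt R\;e^{-\mu s/8}.
\]
\end{proposition}

\begin{proof}
We use the method of Combes and Thomas \cite{CT}. Let $\Gamma$ be the positively oriented boundary of the strip $|{\rm Re}\,z|<\mu/2$. The form $*\omega$ is orthogonal to the kernel of $D$, and so
\[
\eta=\frac1{2\pi i}\int_\Gamma z^{-1}(D-z)^{-1}{*\omega}\;dz .
\]
For $z\in\Gamma$, the distance from $z$ to the spectrum of $D$ is at least $|z|\ge\mu/2$. Let $f=\frac\mu4\,d(\cdot,\gamma)$. The operator $e^fDe^{-f}-D=-*(df\wedge\cdot)$ has norm at most $\mu/4$, whence
\[
\|e^f(D-z)^{-1}e^{-f}\|\le2/|z|.
\]
Integrating over $\Gamma$, one obtains $\|e^f\eta\|_2\le4\mu^{-1}\|e^f\omega\|_2\le C\mu^{-1}\sqrt R$.

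On the ball $B(x,1)$ the form $\eta$ is closed and coclosed, and $f\ge\mu s/8$. Bochner's formula and the mean value inequality give $|\eta(x)|\le C\|\eta\|_{L^2(B(x,1))}$, and the claim follows.
\end{proof}

\subsection{Maps of non-zero degree}

The next statement is an analogue, for the curl operator, of the Vafa--Witten bound \cite{VW,At}. It is important that the spectrum on functions does not enter.

\begin{proposition}\label{P:VW}
Let $N$ be any closed oriented Riemannian 3-manifold, and let $F:N\to S^3$ be a smooth map of non-zero degree to the unit sphere. Then $\sqrt{\lambda(N)}\le C\sup|dF|$.
\end{proposition}

\begin{proof}
Identify $S^3$ with $SU(2)$, and let $U$ be the unitary operator of multiplication by $F$ on $\C^2$-valued 1-forms. Let $P$ be the projection on the positive eigenspaces of $D$. If $G$ is the inverse square root of the Hodge Laplacian, extended by zero on harmonic forms, then $P=\frac12(DG+(DG)^2)$. Thus $P$ is a pseudodifferential projection of order zero. Its principal symbol projects on the line $E$ on which $v\mapsto i\xi\times v$ has eigenvalue $|\xi|$, and the Chern number of $E$ on each cotangent sphere is $\pm2$. By the Atiyah--Singer theorem \cite{AS}, the Toeplitz operator $PUP$, acting on the range of $P$, has index
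\[
\pm\int_{S^*N}c_1(E)\wedge{\rm ch}(F)=\pm2\deg F\ne0 .
\]

Let $\mu=\sqrt{\lambda(N)}$, and let $D_+\ge\mu$ and $D_-\le0$ be the restrictions of $D$ to the range and to the kernel of $P$. The operator $X=(1-P)UP$ satisfies $D_-X-XD_+=Y$, where $Y=(1-P)[D,U]P$. Therefore
\[
X=-\int_0^\infty e^{tD_-}\,Y\,e^{-tD_+}\,dt,\qquad\|X\|\le\mu^{-1}\|[D,U]\|\le C\mu^{-1}\sup|dF| .
\]
The same bound holds with $U^*$ in place of $U$. If its right-hand side were less than $1$, both $PUP$ and its adjoint would be injective, and the index would vanish.
\end{proof}

\section{Rational homology spheres}\label{sec4}

\subsection{The hyperbolicity constant}

\begin{theorem}\label{T1}
Let $M$ be a rational homology 3-sphere of bounded geometry, and let $m$ be the exponent of $H_1(M,\Z)$. Put $\lambda=\lambda(M)$ and $\lambda_\ab=\lambda(M^\ab)$. Then
\begin{align}
\delta(M)&\le C\lambda^{-1/2}\log(2+m/\lambda),\label{T1a}\\
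\delta(M)&\le C\lambda_\ab^{-1/2}\log(2+1/\lambda_\ab).\label{T1b}
\end{align}
\end{theorem}

\begin{proof}
Let $(N,k)$ be one of the two choices of Proposition~\ref{P:phase}, and let $n$ be the degree of $\pi:N\to M$. We shall show that, if $M$ contains an $R$-loop, then
\begin{equation}\label{alt}
R\le C\lambda(N)^{-1/2}\qquad\text{or}\qquad R\le C\lambda^{-1/2}\log(2+k/\lambda).
\end{equation}
Since coexact eigenforms lift to covers, one has $\lambda_\ab\le\lambda$. So \eqref{alt} and Proposition~\ref{P:loop} give both inequalities. As $\lambda\le C$, we may assume that $s=R/20$ is at least $10$.

\emph{Construction of a map to $S^3$.} Let $\eta$ be as in Proposition~\ref{P:decay}, and let $w$ be its phase. Choose a smooth function $\rho\ge0$ with $|d\rho|\le C/s$, which vanishes where $d(\cdot,\gamma)\le s$ and equals $2$ where $d(\cdot,\gamma)\ge2s$. Choose a smooth function $b$ with $|db|\le2$ and $|b-b_0|\le1$. Put
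\[
B=B(o,10s),\qquad Z=\{x\in B:\ \rho(x)\le1,\ |b(x)|\le s\}.
\]
If $x\in Z$, a nearest point of $\gamma$ is within $2s$ of $x$, hence within $12s<R$ of $o$. It is therefore a point $\sigma(t)$, and $|t|\le3s+1$ by \eqref{b0}. Thus $Z\subset B(o,6s)$.

Fix a smooth map $Q:\C\times\R\to S^3$ which is constant outside the open unit ball and maps this ball diffeomorphically onto the complement of a point. Define $F:N\to S^3$ by
\[
F=Q(\rho w,\,b/s)\quad\text{on }\pi^{-1}(B),
\]
where functions on $M$ are pulled back to $N$. This map is constant outside $\pi^{-1}(Z)$, so it extends smoothly to $N$. By \eqref{phase} and Proposition~\ref{P:decay},
\begin{equation}\label{lip}
\sup|dF|\le C\big(s^{-1}+k\mu^{-1}\sqrt R\,e^{-\mu s/8}\big),\qquad\mu=\sqrt\lambda .
\end{equation}

\emph{The degree.} Let $H$ and $\Psi$ be smooth functions which increase from $0$ to $1$ on $[1/4,1/2]$ and on $[-1/2,1/2]$ respectively, and are constant outside these intervals. In the coordinates $(re^{i\vartheta},t)$ of $\C\times\R$, the form $\frac1{2\pi}\,dH(r)\wedge d\vartheta\wedge d\Psi(t)$ has integral $1$ and is supported in the open unit ball. Put $\chi=H(\rho)$ and $\beta=d\Psi(b/s)$. On $B$, the form $(1-\chi)\eta\wedge\beta$ is supported in $Z$. Equations \eqref{phase} and \eqref{thom} then give
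\[
\pm\deg F=kn\int_Bd\chi\wedge\eta\wedge\beta=kn\int_B\omega\wedge\beta=kn\;{\mathbb E}\int_{\gamma_a\cap B}\beta .
\]
The part of $\gamma_a$ inside $B$ is contained in the arc which follows $\sigma([-11s,11s])$. On this arc $\beta$ vanishes outside $B$, and $\Psi(b/s)$ goes from $0$ to $1$. Hence $\deg F=\pm kn\ne0$.

\emph{The alternative.} If $k\mu^{-1}s\sqrt R\,e^{-\mu s/8}\le1$, then \eqref{lip} and Proposition~\ref{P:VW} give the first inequality in \eqref{alt}. Otherwise
\[
e^{\mu R/160}\le k\,(\mu R)^{3/2}\mu^{-5/2},
\]
and so $e^{\mu R/320}\le Ck\lambda^{-5/4}$. Since $\lambda\le C$, this is the second inequality in \eqref{alt}.
\end{proof}

\begin{remark}
For an integer homology sphere, Theorem~\ref{T1} can be written as
\[
\lambda(M)\le C\,\frac{\log^2(2+\delta(M))}{\delta(M)^2}.
\]
The round sphere of radius $r$ has $\lambda=4/r^2$ and $\delta$ proportional to $r$. So the estimate is sharp up to the logarithm.
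\end{remark}

\subsection{Hyperbolic manifolds and expanders}

In constant curvature no assumption on the injectivity radius is needed. That a gap excludes very short geodesics is known \cite{LL,AAGLZ}; we use a quantitative form of this fact.

\begin{corollary}\label{C:hyp}
Every hyperbolic rational homology 3-sphere satisfies
\[
\delta(M)\le C\big(\lambda^{-1}+\lambda^{-1/2}\log m\big).
\]
In particular, $\lambda(M)\,\delta(M)\le C$ for all hyperbolic integer homology spheres.
\end{corollary}

\begin{proof}
By the Margulis lemma, $M$ contains an embedded ball of universal radius, so $\lambda\le C$. Let $\varepsilon=\min(1,{\rm inj}\,M)$. Applying \eqref{T1a} to the metric rescaled by $1/\varepsilon$, one finds
\[
\delta(M)\le C\lambda^{-1/2}\log\big(2+m/(\varepsilon^2\lambda)\big).
\]
It remains to prove that $\log(1/\varepsilon)\le C\lambda^{-1/2}$, and we may assume that $\varepsilon$ is small.

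The shortest closed geodesic then has an embedded tube of radius $T\ge\frac12\log(1/\varepsilon)-C$ \cite{Me}, with metric $dr^2+\cosh^2r\,dz^2+\sinh^2r\,d\vartheta^2$. Put $\theta=2\pi(r-1)/(T-1)$, and consider the Lipschitz forms $\alpha=\sin\theta\,dz$ and $\beta=(1-\cos\theta)\,d\vartheta$ on $1\le r\le T$, extended by zero. If $A$ is $2\pi$ times the length of the geodesic, then $|\int\alpha\wedge d\beta|=\pi A$, whereas $\|d\alpha\|_2^2$ and $\|d\beta\|_2^2$ are at most $CA/(T-1)$. Inequality \eqref{CS2} gives $T-1\le C\lambda^{-1/2}$.
\end{proof}

\begin{corollary}\label{C:exp}
For every $a>0$ there is $c_a>0$ with the following property. Let $M$ be a rational homology 3-sphere of bounded geometry and of diameter $L$, whose first positive eigenvalue on functions is at least $a$. Then
\[
\lambda(M^\ab)\le c_a^{-1}L^{-2}\log^2(2+L).
\]
If moreover $\lambda(M)\ge a$, then $H_1(M,\Z)$ contains an element of order at least $c_a\,{\rm vol}(M)^{c_a}$.
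\end{corollary}

\begin{proof}
Here the constants may depend on $a$. The graph of a net in $M$ has bounded degree, is uniformly quasi-isometric to $M$, and has a spectral gap bounded below \cite{Man}. By Malyshev's theorem \cite{Ma}, the hyperbolicity constant of such a graph is at least a constant times its diameter. Under a quasi-isometry with bounded constants, $1+\delta$ changes by a bounded factor (apply \cite[III.H.1.9]{BH} after rescaling). Hence $\delta(M)\ge cL-C$. The two claims follow from \eqref{T1b} and \eqref{T1a}, because ${\rm vol}(M)\le Ce^{2L}$.
\end{proof}

\begin{remark}
Zung \cite{Zu} has constructed rational homology spheres of bounded geometry and arbitrarily large volume with a uniform spectral gap in all degrees. By the proof above, their hyperbolicity constants are unbounded. So $m$ cannot be removed from \eqref{T1a}.
\end{remark}

\section{$L^p$-cohomology and hyperbolicity}\label{sec5}

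In this section and in the next one, $M$ has bounded geometry and $H_1(M,\Z)=0$. The constants may depend on the exponents.

\subsection{The Chern--Simons pairing}

For $1<r<\infty$, let $L^rH^j(M)$ be the space of closed $j$-forms in $L^r$, modulo those which are differentials of $(j-1)$-forms in $L^r$. It is \emph{Hausdorff}, or has no torsion, when the second space is closed in the first. We write $r'=r/(r-1)$.

\begin{definition}
Let $K_r(M)\in[0,\infty]$ be the best constant in the inequality
\begin{equation}\label{CSp}
\Big|\int_M\alpha\wedge d\beta\Big|\le K_r(M)\,\|d\alpha\|_r\|d\beta\|_{r'}
\end{equation}
for smooth compactly supported real 1-forms $\alpha$ and $\beta$.
\end{definition}

The pairing is symmetric, so $K_r=K_{r'}$. If $L^rH^2(M)$ is Hausdorff, the open mapping theorem provides a primitive $\eta$ of $d\alpha$ whose $L^r$ norm is at most a fixed multiple of $\|d\alpha\|_r$. Since $\int\alpha\wedge d\beta=\int\eta\wedge d\beta$, it follows that $K_r<\infty$. From now on
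\[
p=\min(r,r'),\qquad q=\max(r,r').
\]

\subsection{Regularization}

Fix a maximal $1/20$-separated set $\{y_j\}$, and a smooth partition of unity $\{\kappa_j\}$ subordinate to the balls $B_j=B(y_j,1/10)$, with $|d\kappa_j|\le C$.

\begin{proposition}\label{P:reg}
Let $\omega$ be a smooth 2-form, and let $\eta\in L^p_{\rm loc}$ satisfy $d\eta=\omega$. There is a smooth 1-form $\eta'$ with $d\eta'=\omega$ such that, for all $l$,
\[
\sup_{B_l}|\eta'|\le C\Big(\|\eta\|_{L^p(B(y_l,1))}+\sup_{B(y_l,1)}|\omega|\Big).
\]
\end{proposition}

\begin{proof}
On $B_j'=B(y_j,3/10)$, the Poincar\'e lemma gives a smooth primitive $\alpha_j$ of $\omega$ with $|\alpha_j|\le C\sup_{B_j'}|\omega|$. Write $\eta-\alpha_j=df_j$ on $B_j'$, with $\|f_j\|_p\le C\|\eta-\alpha_j\|_p$. Put $\eta'=\eta-d\sum_j\kappa_jf_j$. On $B_l$ one has
\[
\eta'=\sum_j\kappa_j\alpha_j-\sum_j(f_j-f_l)\,d\kappa_j ,
\]
where only a bounded number of indices $j$ occur, and $B_l\subset B_j'$ for all of them. The function $f_j-f_l$ has the smooth differential $\alpha_l-\alpha_j$. It is therefore smooth on $B_l$, and its supremum is controlled by its $L^p$ norm and by $\sup|\alpha_l-\alpha_j|$.
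\end{proof}

\subsection{An area inequality}

\begin{proposition}\label{P:area}
Let $R\ge10$, let $\gamma$ be an $R$-loop or a geodesic line centred at $o$, and let $\eta\in L^p_{\rm loc}$ be a primitive of its smoothed current $\omega$. Then
\[
R^2\le C(1+K_p)\,A^2,\qquad\text{where}\quad A=\|\eta\|_{L^p(B(o,3R))}+R^{1/p}.
\]
\end{proposition}

\begin{proof}
Let $g_0=(R-d(o,\cdot))_+$, and let $h_0$ be the function $b_0$ truncated between $\pm(2R-d(o,\cdot))_+$. These functions are 1-Lipschitz, $h_0=b_0$ on $B(o,R)$, and
\[
\int_\gamma g_0\,dh_0=\int_{-R}^R(R-|t|)\,dt=R^2 .
\]
Choose smooth functions $g$ and $h$ supported in $W=B(o,2R+1)$, within $1$ of $g_0$ and $h_0$, with $|dg|,|dh|\le2$. Compose $g,h$ with $\gamma_a$, and $g_0,h_0$ with $\gamma$. The corresponding compositions differ by at most $2$, and all four have total variation at most $CR$. The identity
\[
\int g\,dh-\int g_0\,dh_0=\int(g-g_0)\,dh-\int(h-h_0)\,dg_0
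\]
then shows that
\begin{equation}\label{lower}
\int_M\omega\wedge g\,dh\ge R^2-CR .
\end{equation}

We now bound the same integral from above. Let $\eta'$ be given by Proposition~\ref{P:reg}. The sequence $\sup_{B_l}|\eta'|$, for the balls $B_l$ which meet $W$, has $\ell^p$ norm at most $CA$. Since $p\le q$, the norms of $\eta'$ in $L^p(W)$ and in $L^q(W)$ are both at most $CA$.

Let $w$ be the phase of $\eta'$, with $N=M$ and $k=1$. Choose a smooth function $0\le\chi\le1$ with $|d\chi|\le C$, which vanishes where $d(\cdot,\gamma)\le1$ and equals $1$ where $d(\cdot,\gamma)\ge2$. The set $W\cap\{\chi\ne1\}$ has volume at most $CR$. The function $u=\chi w$ is smooth on $M$, and $du=(d\chi+2\pi i\chi\eta')w$. Consequently
\[
\|du\|_{L^p(W)}+\|du\|_{L^q(W)}\le CA .
\]
Moreover $du\wedge d\bar u=-2\pi i\,d(\chi^2)\wedge\eta'$, and \eqref{thom} gives
\[
\omega=\frac i{2\pi}\,du\wedge d\bar u+d\big((1-\chi^2)\eta'\big).
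\]
We multiply this equation by $g\,dh$ and integrate. The forms $\alpha=g\,du$ and $\beta=h\,d\bar u$ have compact support, with $d\alpha=dg\wedge du$ and $d\beta=dh\wedge d\bar u$. Inequality \eqref{CSp}, applied to their real and imaginary parts, yields
\[
\Big|\int du\wedge d\bar u\wedge g\,dh\Big|=\Big|\int\alpha\wedge d\beta\Big|\le CK_pA^2 .
\]
The second term contributes
\[
\Big|\int(1-\chi^2)\,\eta'\wedge dg\wedge dh\Big|\le CA\,R^{1/q}\le CA^2 .
\]
Since $R\le A^2$, the claim follows from \eqref{lower}.
\end{proof}

\subsection{Hyperbolicity}

\begin{theorem}\label{T2}
Let $M$ be a 3-manifold of bounded geometry with $H_1(M,\Z)=0$, and let $1<r<\infty$. Then
\[
\delta(M)\le C\,(1+K_r(M))^{3q/2},\qquad q=\max(r,r').
\]
In particular, if $L^rH^2(M)$ is Hausdorff for one value of $r$, then $M$ is Gromov hyperbolic.
\end{theorem}

\begin{proof}
Assume that $K=K_r=K_p$ is finite, and let $\gamma$ be an $R$-loop with $R\ge10$. Since $H^2_c(M,\R)\simeq H_1(M,\R)=0$, its smoothed current $\omega$ has a compactly supported primitive. By \eqref{CSp}, for every compactly supported 1-form $\beta$,
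\[
\Big|\int\omega\wedge\beta\Big|\le K\|\omega\|_p\|d\beta\|_q .
\]
The Hahn--Banach theorem gives a 1-form $\eta$ with $d\eta=\omega$ and $\|\eta\|_p\le K\|\omega\|_p\le CKR^{1/p}$. By Proposition~\ref{P:area},
\[
R^2\le C(1+K)^3R^{2/p},
\]
that is, $R\le C(1+K)^{3q/2}$. Proposition~\ref{P:loop} concludes the proof.
\end{proof}

\begin{remark}
Theorem~\ref{T2} explains, without any computation, why ${\rm Sol}$ \cite{GoT} and ${\mathbb H}^2\times\R$ have torsion in degree two for every exponent. For Lie groups, hyperbolicity is also detected by the $L^p$-cohomology in degree one \cite{CoT}; no symmetry is assumed here.
\end{remark}

\section{Non-vanishing of $L^p$-cohomology}\label{sec6}

We shall apply Proposition~\ref{P:area} to a geodesic line. The use of a line and of curves linking it goes back to the work of Gromov and Lawson on scalar curvature \cite{GL}. In this section the constants may also depend on $M$.

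\subsection{Existence of a line}

\begin{proposition}\label{P:line}
Let $M$ be non-compact and Gromov hyperbolic. Suppose that, for all large $t$, there is $C_t$ such that $\|f\|_t\le C_t\|df\|_t$ for all compactly supported smooth functions $f$. Then $M$ contains a geodesic line.
\end{proposition}

\begin{proof}
Any two points of the Gromov boundary are joined by a line \cite[III.H.3.2]{BH}. So, if there is no line, the boundary is a single point, represented by a ray $\varrho$ starting at $o$. Let $(x|y)$ be the Gromov product at $o$, and put $\varphi(x)=\lim_{n\to\infty}(x|\varrho(n))$. This function is 1-Lipschitz, and it is proper because the boundary has only one point. Thinness of triangles gives
\[
d\big(x,\varrho(\varphi(x))\big)\le d(o,x)-\varphi(x)+C .
\]

For small $\varepsilon>0$, the chain construction of visual metrics \cite[III.H.3.21]{BH}, carried out with chains in $M$, gives a symmetric function $d_\varepsilon$ which satisfies the triangle inequality and
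\[
c\,e^{-\varepsilon(x|y)}\le d_\varepsilon(x,y)\le e^{-\varepsilon(x|y)}.
\]
Define $\psi$ by $e^{-\varepsilon\psi(x)}=\liminf_nd_\varepsilon(x,\varrho(n))$, so that $|\psi-\varphi|\le C$. If $d(x,y)\le1$, then
\[
|e^{-\varepsilon\psi(x)}-e^{-\varepsilon\psi(y)}|\le e^{-\varepsilon(x|y)}\le Ce^{-\varepsilon d(o,x)},
\]
and therefore
\[
|\psi(x)-\psi(y)|\le C\exp\big\{-\varepsilon\,d\big(x,\varrho(\varphi(x))\big)\big\}.
\]

For large $T$, the function $f=\sum_j(T-\psi(y_j))_+\,\kappa_j$ has compact support, contained in $\{\varphi\le T+C\}$, and $f\ge T-C$ on $B(o,1)$. If $\varepsilon t>2$, the bound on the volume of balls gives
\[
\int_M|df|^t\le C\sum_{0\le n\le T+C}\int_Me^{-\varepsilon t\,d(x,\varrho(n))}\,dx\le CT .
\]
Hence $T^t\le CT$, which is impossible for $t>1$ and large $T$.
\end{proof}

\subsection{The first two cohomology spaces}

\begin{theorem}\label{T3}
Let $M$ be a non-compact 3-manifold of bounded geometry with $H_1(M,\Z)=0$, and let $1<r<\infty$. If $L^rH^1(M)=0$, then $L^rH^2(M)\ne0$; if in addition $r\ge2$, then $L^rH^2(M)$ is not Hausdorff.

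In particular, the $L^r$-cohomology of a uniformly contractible open 3-manifold of bounded geometry is non-zero for every $1<r<\infty$.
\end{theorem}

\begin{proof}
Assume that $L^rH^1(M)=0$. As the volume is infinite, the open mapping theorem gives $\|f\|_r\le C\|df\|_r$. Applying this to powers of $|f|$, we obtain $\|f\|_t\le C_t\|df\|_t$ for all $t\ge r$ and all compactly supported $f$. The case $t=q$ and the Hahn--Banach theorem imply:
\begin{itemize}
\item[(a)] every 3-form $\tau\in L^p$ is the differential of a 2-form of $L^p$ norm at most $C\|\tau\|_p$.
\end{itemize}
Suppose that the conclusion of the theorem fails. We claim that:
\begin{itemize}
\item[(b)] every closed 2-form $\zeta\in L^p$ is the differential of a 1-form of $L^p$ norm at most $C\|\zeta\|_p$.
\end{itemize}
When $r=p<2$, this is the assumption $L^pH^2(M)=0$. When $r=q\ge2$, the assumption is that $L^qH^2(M)$ is Hausdorff. Given a compactly supported 1-form $\beta$, there is then $\beta'$ with $d\beta'=d\beta$ and $\|\beta'\|_q\le C\|d\beta\|_q$. One has $\beta-\beta'=df$ with $f\in L^q$, and $\int\zeta\wedge df=0$ because $M$ is complete. Thus $|\int\zeta\wedge\beta|\le C\|\zeta\|_p\|d\beta\|_q$, and (b) follows from the Hahn--Banach theorem.

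By (b), $K_p<\infty$. Theorem~\ref{T2} and Proposition~\ref{P:line} show that $M$ contains a geodesic line. Let $o$ be a point on it and let $\omega$ be its smoothed current. For large $R$, put $f=d(o,\cdot)/R$ and $d_f=e^{-f}d\,e^f=d+df\wedge\cdot$. The form $\zeta_0=e^{-f}\omega$ satisfies
\[
d_f\zeta_0=0,\qquad\|\zeta_0\|_p\le CR^{1/p}.
\]

We solve $d_f\eta_0=\zeta_0$ by iteration. Let $\zeta_n\in L^p$ satisfy $d_f\zeta_n=0$, so that $\|d\zeta_n\|_p\le CR^{-1}\|\zeta_n\|_p$. By (a), there is $v_n$ with $dv_n=d\zeta_n$ and $\|v_n\|_p\le CR^{-1}\|\zeta_n\|_p$. By (b), $\zeta_n-v_n=d\alpha_n$ with $\|\alpha_n\|_p\le C\|\zeta_n\|_p$. The form
\[
\zeta_{n+1}=\zeta_n-d_f\alpha_n=v_n-df\wedge\alpha_n
\]
is again $d_f$-closed, and $\|\zeta_{n+1}\|_p\le\frac12\|\zeta_n\|_p$ when $R$ is large. So $\eta_0=\sum_n\alpha_n$ is a solution, with $\|\eta_0\|_p\le CR^{1/p}$.

The form $\eta=e^f\eta_0$ is a primitive of $\omega$, and $\|\eta\|_{L^p(B(o,3R))}\le CR^{1/p}$. Proposition~\ref{P:area} gives $R^2\le CR^{2/p}$ for all large $R$. Since $p>1$, this is a contradiction.
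\end{proof}

\begin{remark}
All the cases of Theorem~\ref{T3} occur in ${\mathbb H}^3$, see \cite{Pa}. There $L^rH^1$ vanishes exactly when $r\le2$, $L^rH^2$ is non-zero exactly when $r\le2$, and $L^rH^2$ is Hausdorff exactly when $r\ne2$.
\end{remark}

\section{Conclusions}\label{sec7}

We have shown that, on a 3-manifold of bounded geometry without first homology, a bound on the Abelian Chern--Simons pairing is a form of negative curvature on a large scale. For closed manifolds, Theorem~\ref{T1} gives an upper bound for the first coexact eigenvalue in which neither the volume nor the diameter appears. Corollary~\ref{C:hyp} extends it, with a weaker exponent, to all hyperbolic rational homology spheres. Torsion enters only through the logarithm of its exponent. As a consequence, a gap in all degrees requires homology classes of polynomially large order, and it is lost on the universal Abelian cover (Corollary~\ref{C:exp}).

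For open manifolds, the phase of the potential allows one to replace the index theorem by a cup product. This is why Theorems~\ref{T2} and~\ref{T3} hold for all exponents $1<p<\infty$.

We do not know whether the term $1/\lambda$ can be removed from the logarithm in \eqref{main}, and we make no claim in higher dimensions. Our argument uses the fact that curves have codimension two, so that their linking numbers are the periods of a circle-valued function.

\end{document}
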